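# Smale's 17th Problem over the Reals in Average Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $F$ be a system of $d-1$ independent real Kostlan polynomials in $d$ variables, with $N$ coefficients in total. The real version of Smale's 17th problem asks for a uniform algorithm that finds an approximate real zero of $F$ in time polynomial in $N$ on average. For large $d$, earlier algorithms need either fewer equations or a degree of at least $d^2$, and their guarantees hold only on an event of large probability.

We solve the problem for all degrees. We give a deterministic algorithm that returns an approximate real zero, or correctly reports that there is none, in expected time $N^{O(1)}$. Its main component is a family of routines, indexed by $k\le d^{0.68}$, that run in time $N^{O(1)}e^{k^{4/3}}$ and fail with probability at most $e^{-ck^{3/2}}$. The proof applies Gaussian conditioning to an iteration with orthogonal increments and non-separable nonlinearities, and uses random perturbations to remove degeneracies.

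## 1 Introduction

Random polynomial systems have long been the benchmark for numerical equation solving. The standard model is $F=(F_1,\dots,F_n)$, with $n=d-1$ and

$$F_i(x)=\sum_{|\alpha|=p_i}\sqrt{p_i!/\alpha!}\;a_{i,\alpha}\,x^\alpha ,\qquad a_{i,\alpha}\sim_{iid}\mathsf N(0,1).$$

Equivalently, $\mathbb E F_i(x)F_i(x')=\langle x,x'\rangle^{p_i}$. Smale [Sma98] asked whether a uniform algorithm can find an approximate zero in average polynomial time. Over $\mathbb C$ the answer is positive [BP09, Lai17]. Smale also raised the real problem, which he described as more difficult.

The strongest result over $\mathbb R$ is due to Montanari and Subag [MS24]. For large $d$ it has two restrictions:

- Unless some degree is at least $d^2$, order $\sqrt{d\log d}$ equations must be removed.
- It holds on an event of large probability, and does not bound the average time of an algorithm that is always correct.

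This paper removes both. The second is a question of large deviations. General solvers take time at least exponential in $d$, so they may be called only on a correspondingly rare set of inputs. Yet even the probability that $F$ has no real zero was only known to be $O(d^{-1/2})$ [Sub23].

We start from the method of Berthier, Montanari and Nguyen [BMN17] for approximate message passing. They project each new direction away from the earlier ones, so that Gaussian conditioning is exact even for non-separable updates. When this construction degenerates, they perturb the problem at random and then compare with the original. Our updates are regularized inverses of the Jacobian, and our degeneracy is that every projection uses up a dimension, while a square system has none to spare. We proceed in three steps.

1. We set $k$ equations aside. An iteration with orthogonal increments solves the others.
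2. We show that, among $e^{k^{4/3}}$ outputs, one also solves the last $k$ equations, except with probability $e^{-ck^{3/2}}$.
3. Polynomial time requires $k$ to be smaller than the number of iterations. We recover the used dimensions by replacing their Hessian entries with artificial Gaussians, and prove that the replacement is negligible in suitable norms.

The algorithm doubles $k$ until it succeeds. The failure probability decreases faster than the cost increases, which bounds the expected time.

Section 2 reviews related work and Section 3 states the results. The proofs occupy Sections 4 and 5, with general tools in the appendix.

### 1.1 Vignette: intersections of quadrics

Take all $p_i=2$. There are $2^n$ complex projective zeros, of which $2^{n/2}$ are real on average, so sampling complex zeros does not help.

The following scales explain our iteration. The Jacobian has about $K$ singular values below $K/\sqrt d$. A step of squared length of order $K/d$ in those directions reduces the residual, through the Hessian, by order $K^{3/2}/d$. Its effect in the other directions is removed by a Newton correction. Thus a bounded number of steps halves $K$.

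## 2 Further related work

The condition-based analysis of polynomial systems is due to Shub and Smale [SS93]. Beltrán and Pardo [BP09] gave a randomized solution of the complex problem. Bürgisser and Cucker [BC11] obtained deterministic average time $N^{O(\log\log N)}$, treating large degrees by a separate solver, as we do. Lairez [Lai17] removed the randomness by extracting it from the digits of the input, an idea we borrow.

Over the reals, Paouris, Phillipson and Rojas [PPR19] treat binomial systems. Descent with orthogonal increments was introduced for spin glasses by Subag [Sub21], and Hessian descent is the basis of [MS24]. The recent paper [MS26] characterizes the macroscopic residual attainable by Lipschitz algorithms on rotationally invariant Gaussian systems.

The conditioning technique goes back to Bolthausen [Bol14] and Bayati and Montanari [BM11]. We also use several other known devices:

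- slower and more reliable routines, run in sequence to obtain expected polynomial time [DF89];
- a second moment bound strengthened by concentration [Fri90];
- characteristics for matrix Brownian motion [SW19];
- Gaussian oversampling [HMT11].

## 3 Main results

### 3.1 Definitions

As in [MS24], we assume $p_i\ge2$ and work with a Blum–Shub–Smale machine with unit-cost arithmetic, comparisons and square roots. Let $p=\max p_i$, let $N$ be the number of coefficients, and let $\|F\|$ be the Euclidean norm of $(a_{i,\alpha})$.

A unit vector $x$ is an *approximate zero* if the spherical Newton iterates from $x$ satisfy $|x^j-z|\le2^{1-2^j}|x-z|$ for a real zero $z$. Put $\mu(x)=\|(\nabla F(x)|_{x^\perp})^{-1}\|_{\rm F}$. By the projective $\alpha$-theorem and the higher derivative estimate [SS93, Mal94], there is an absolute $\alpha_0>0$ such that $x$ is an approximate zero whenever

$$p^2\,\|F\|\,\mu(x)^2\,|F(x)|\le\alpha_0. \tag{1}$$

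We call $x$ *certified* if $\|F\|\le N^2$, $\mu(x)\le2^N$ and $|F(x)|\le2^{-10N}$. For large $N$ this implies (1), even after one coefficient is changed by $2^{-20N}$.

### 3.2 Average complexity

**Theorem 1.** *There are a deterministic uniform algorithm and an absolute constant $C$ such that the following holds for all $d\ge2$ and all degrees. Whenever the algorithm halts, it returns an approximate zero of $F$ or correctly reports that $F$ has no zero on the real unit sphere. Its expected running time is at most $N^C$.*

The theorem rests on a tradeoff between time and failure probability. Write $\ell=\log d$.

**Theorem 2.** *There are absolute constants $c,C,d_0$ with the following property. Let $d\ge d_0$ and $p\le d^2$, and assume one of*

**(A1)** $\ell^{64}\le k\le d^{0.68}$;

**(A2)** $\ell^{1/2}\le k\le\ell^{64}$ *and* $p\le\ell^{100}$.

*Then a randomized routine with worst-case time $N^Ce^{k^{4/3}}$ returns a certified point with probability at least $1-e^{-ck^{3/2}}$.*

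**Corollary 3.** *If $d\ge d_0$ and $p\le d^2$, then $F$ has no real zero with probability at most $e^{-cd^{1.02}}$.*

The constants are very large, and we make no claim about bit complexity.

## 4 Proof of Theorem 2 (Time versus failure probability)

We first derive the theorem from a sequence of lemmas. Their proofs are in Section 4.6.

### 4.1 Notations

Constants $c,C$ are absolute, $\asymp$ means equality up to such constants, and $d$ is large. We ignore integer parts. Let

$$m=n-k,\qquad H=k^{1/32},\qquad F=(f,h),$$

where $f$ consists of the first $m$ equations. An event is *negligible* if its probability is at most $Ce^{-ck^{3/2}}$. The facts (G1)–(G6) are listed in Appendix A.

For a linear map $B$, let $\mathcal N_B(z)=z\,\mathrm{tr}(z+B^{\mathsf T}B)^{-1}$. By interlacing, a perturbation of rank $r$ or a restriction to codimension $r$ changes $\mathcal N_B$ by at most $r$.

We call $B$ *$(z,K)$-regular* if $\mathcal N_B(z)\le CK$ and $B^{\mathsf T}B$ has at least $cK$ eigenvalues below $z$. These two constants come from Lemmas 11 and 12, and are fixed before the small constants $\theta,\kappa$ below.

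### 4.2 The orthogonal iteration

Let $\mathcal F_0$ be a Euclidean space of dimension $m+k_0$, and let $\Phi(y)=\Phi(0)+J_0y+\Psi(y)\in\mathbb R^m$. The $\Psi_i$ are independent centered Gaussian polynomials with covariance $\chi_i(\langle y,y'\rangle)$. We need two instances.

**(K)** Here $\Phi(y)=f(x_0+y)$ with $|x_0|=1$ and $\mathcal F_0\subset x_0^\perp$, so $\chi_i(q)=(1+q)^{p_i}-1-p_iq$. With $\varphi(u)=u/(1+u)$, set

$$\epsilon_t=(1-\kappa)^{t-1},\quad \varrho_t=\prod_{s\le t}(1+\epsilon_s),\quad \delta_t=\varrho_t-\varrho_{t-1},\quad K_t=k_0+\sum_i\varphi\Big(\frac{(1+\epsilon_t)^{p_i-1}-1}{\theta}\Big).$$

Then $\varrho_t\le C$ and $\delta_t\asymp\epsilon_t$. Take $\Delta_1$ uniform on the unit sphere of $\mathcal F_0$, $b_1=0$ and $w_1=\Phi(\Delta_1)$.

**(Q)** Here $\chi_i(q)=q^2/2$, and $\Phi(0),J_0$ are deterministic. Set $\delta_t=\delta_1(1-\kappa)^{t-1}$ and $K_t=k+\delta_t/\theta$. Take $\Delta_1\in\ker J_0$ with $|\Delta_1|^2=\delta_1$, $b_1=\Phi(0)$ and $w_1=\Psi(\Delta_1)$.

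We construct $y_t=\Delta_1+\dots+\Delta_t$, where $\Delta_s=\sqrt{\delta_s}\,e_s$ and the $e_s$ are orthonormal. We maintain $\Phi(y_t)=b_t+w_t$, with $b_t$ short and $w_t$ fresh Gaussian noise. In case (K) we write $x_t=x_0+y_t$.

Let $q_t=|y_t|^2$, $J_t=\nabla\Phi(y_t)$ and $\mathcal F_t=\mathcal F_0\ominus\mathrm{span}(e_1,\dots,e_t)$. Define

$$S_t=\mathrm{diag}\Big(\frac{\chi_i'(q_t)-\chi_i'(q_{t-1})}{\delta_t}\Big)^{-1/2},\quad B_t=S_tJ_{t-1}|_{\mathcal F_t},\quad A_t=\frac{S_t(J_t-J_{t-1})|_{\mathcal F_t}}{\sqrt{\delta_t}}.$$

By convexity, $S_t$ is non-increasing in $t$. Put $z_t=\eta_t^2=\delta_tK_t/\theta$ and $R_t=(z_t+B_t^{\mathsf T}B_t)^{-1}$. Let $\beta_t$ be the unit vector along $S_tb_t$, or a fixed unit vector if $b_t=0$.

Step $t$ draws a standard Gaussian $\gamma_t\in\mathcal F_t$ and solves for $(v_t,\zeta_t)$:

$$B_tv_t+S_tw_t=\eta_t\zeta_t,\qquad B_t^{\mathsf T}\zeta_t+\eta_tv_t=-s_t\,(A_t^{\mathsf T}\beta_t+\gamma_t). \tag{2}$$

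The scalar $s_t>0$ is chosen so that $|v_t|^2=\delta_{t+1}$, and $\Delta_{t+1}=v_t$. If no such scalar exists, take a random direction in $\mathcal F_t$. With $a_t=\sqrt{\delta_t}\langle\beta_t,A_t\Delta_{t+1}\rangle$, set

$$b_{t+1}=b_t+S_t^{-1}(\eta_t\zeta_t+a_t\beta_t),\qquad w_{t+1}=\sqrt{\delta_t}\,S_t^{-1}(I-\beta_t\beta_t^{\mathsf T})A_t\Delta_{t+1}+n_{t+1},$$

where $n_{t+1}=\Phi(y_{t+1})-\Phi(y_t)-J_t\Delta_{t+1}$.

Let $\mathcal G_t$ be generated by $\Delta_1,b_1,B_1,\dots,B_t$ and $(w_s,A_s^{\mathsf T}\beta_s,\gamma_s)_{s<t}$. For $t\ge2$, include also the restriction of $\Phi$ to $\mathrm{span}(e_1,\dots,e_{t-1})$.

**Lemma 4.** *Given $\mathcal G_t$, the matrix $A_t$ has i.i.d. standard Gaussian entries, and $w_t$ is an independent centered Gaussian vector with*

$$p^{-1}\delta_t^2I\preceq\mathrm{Cov}(S_tw_t)\preceq3\delta_t^2I.$$

*Moreover, $J_t|_{\mathcal F_t}$ is the restriction of $J_0+W_t$. Here $W_t$ is independent of $J_0$, and its entries are independent Brownian motions evaluated at time $\chi_i'(q_t)$ in row $i$.*

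**Lemma 5.** *There are absolute $\theta,\kappa>0$ and $C_*\ge1$ with the following property. Suppose that $B_t$ is $(z_t,K_t)$-regular, $m-\dim\mathcal F_t\le K_t$, and $|S_tb_t|\le C_*\delta_t\sqrt{K_t}$. Let $\bar s_t=(\delta_{t+1}/(2z_t\,\mathrm{tr}R_t^2))^{1/2}\asymp\delta_t$. Then, with conditional probability $1-Ce^{-cK_t}$,*

$$s_t/\bar s_t\in[0.9,1.1],\qquad|\eta_t\zeta_t|\le C\delta_t\sqrt{K_t},\qquad|S_{t+1}b_{t+1}|\le C_*\delta_{t+1}\sqrt{K_{t+1}}.$$

A *run* reserves a further subspace $E\perp\mathcal F_0$ of dimension $k/8$ in the domain of $\Phi$, and iterates in $\mathcal F_0$ with $k/2\le k_0\le k$. In case (K) we take $E\perp x_0$. In case (Q) we take $E$ in the kernel of the linear part.

**Lemma 6.**

*(a) In case (K), if $K_t\ge C(t+\ell)$, then $B_t$ is $(z_t,K_t)$-regular with probability $1-Ce^{-cK_t}$.*

*(b) Under (A1), a run of type (K) with a suitable $T=O(H)$ gives $x=x_T/|x_T|$ such that, with probability $1-e^{-ck}$,*

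$$|f(x)|\le e^{-10H},\qquad\sigma_{\min}(\nabla f(x)|_{x^\perp})\ge1/d.$$

*(c) In case (Q), suppose that $\mathcal N_{J_0}(z)\asymp\sqrt z$ for $M\le\sqrt z\le M'$, where $k^2\le M$, $CM\le\delta_1\le cM'$ and $M'\le e^H$. Suppose also that $|\Phi(0)|\le\delta_1^{3/2}$. With probability $1-e^{-ck}$, a run of $T\le H$ steps satisfies the conclusions of Lemma 5 throughout, and $\sigma_{\min}(\nabla\Phi(y_T)|_{\mathcal F_T\oplus E})\ge c$.*

### 4.3 Trials and selection

Fix a subspace $L$ of dimension $d^{0.9}$. Write

$$h=h_0+\sigma_1h_*+\sigma_2G,\qquad\sigma_1,\sigma_2\le1/2,$$

with independent Gaussian summands. Here $h_*$ is Kostlan, and $G_i$ has covariance $\langle P_Lx,P_Lx'\rangle^2\langle x,x'\rangle^{p_i-2}$. This kernel is dominated by the Kostlan kernel. Hence $h_0$ exists, and its covariance is at least half the Kostlan covariance. The summands can be sampled given $h$ in time $N^{O(1)}$, and we do this once.

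The routine makes $e^{k^{4/3}}$ *trials*, which are i.i.d. given $(f,h_0,h_*)$. A trial starts from $x_0=(u+u')/\sqrt2$. Conditionally on the past, $u$ is a uniform unit vector in a subspace of $L$ of codimension at most $k$, and $u'$ is one in such a subspace of $L^\perp$.

The trial outputs a unit vector $x$. The routine then performs $N$ Newton steps for $F$ in a hyperplane specified below, normalizes, and checks whether the result is certified.

Put $c_*=\varrho_T^{-1/2}\ge c$. A trial is *aligned* if

$$|P_L(x-c_*x_0)|+|\langle x,x_0\rangle-c_*|\le Cd^{-0.05}.$$

The output of iteration (K) is aligned with probability $1-e^{-cd^{0.9}}$, because $y_T$ is uniformly oriented in $\mathcal F_0$.

**Lemma 7.** *Condition on $(f,h_0,h_*)$. Let $\nu$ be a probability measure on aligned trials with density at most $e^{CkH}$ with respect to the law of a trial. Let $\mathsf c$ be an $\mathbb R^k$-valued function of the trial with $|\mathsf c|^2\le Ck$. Outside a negligible event for $G$,*

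$$\nu\{|\mathsf c+G(x)|\le e^{-10H}\}\ge e^{-k^{1.3}}.$$

We also use the following observation. An aligned output has $\langle x,u'\rangle\ge c$. For a fixed subspace $W$ of dimension at most $c'd$, concentration of $|P_Wu'|$ therefore gives, conditionally on the system,

$$\mathbb P\big(\text{aligned and }\mathrm{dist}(x,W)\le c''\big)\le e^{-cd}. \tag{3}$$

### 4.4 The case of many spare dimensions

Assume (A1), so that $H\ge\ell^2$. Take $\sigma_1=e^{-H}$ and $\sigma_2=1/2$. A trial makes $\sqrt k$ runs of type (K), each orthogonal to all points visited by the earlier ones, and outputs the endpoint of a uniformly chosen run. This uses $O(H\sqrt k)\ll k$ dimensions. Newton's method is run in $x+x^\perp$.

Earlier runs reveal only coefficients of degree at most one in the remaining variables. Since $p_i\ge2$, each run sees a fresh Kostlan system.

Call an endpoint *good* if it is aligned, satisfies Lemma 6(b), and has $|h_0(x)|^2\le16k$. The first two conditions fail with conditional probability at most $e^{-ck}$ in each run. The endpoints are orthogonal, so $\sum|h_0(x)|^2\le2k^{3/2}$ outside a negligible event. Hence at least $3/4$ of the endpoints are good, outside a negligible event. By Markov's inequality, outside a negligible event for $(f,h_0)$, a trial is good with conditional probability at least $1/2$.

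For a good trial let $\mathcal K=\ker\nabla f(x)\cap x^\perp$, of dimension $k$. We need $h(x)$ to be small and $\nabla h(x)|_{\mathcal K}$ to be invertible. We obtain the two properties from independent parts of $h$.

*An auxiliary subspace.* Let $Z$ be a $k\times d$ standard Gaussian matrix, used only in the analysis. The vector $Zx$ is independent of $Z|_{x^\perp}$. With probability at least $e^{-11kH}$, therefore,

$$|Zx|\le e^{-10H},\qquad\sigma_{\min}(Z|_{\mathcal K})\ge1/d,$$

and all singular values of $Z$ lie in $[1,d]$. By averaging we can fix $Z$, depending on $(f,h_0)$, so that these properties hold for a fraction $e^{-11kH}$ of the good trials. Let $\nu$ be the law of those trials. Let $x'$ be the normalized projection of $x$ on $\ker Z$, so that $|x-x'|\le2e^{-10H}$.

*Values.* Reveal $h_*|_{\ker Z}$ and apply Lemma 7 with $\mathsf c=2h_0(x)+2\sigma_1h_*(x')$. The selected trials have total probability at least $e^{-2k^{1.3}}$. By (G2), they satisfy $|F(x)|\le d^Ce^{-10H}$.

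*Derivatives.* Let $P$ project on the row space of $Z$. The $k\times k$ field $\Xi(x')=\nabla h_*(x')|_{\mathrm{ran}P}$, for $x'\in\ker Z$, is independent of everything revealed. Its entries are independent, with covariance $p_i\langle x',x''\rangle^{p_i-1}$ in row $i$. Up to an error $d^Ce^{-10H}$,

$$\nabla h(x)|_{\mathcal K}=\text{a revealed matrix}+\sigma_1\,\Xi(x')\,P|_{\mathcal K},\qquad\sigma_{\min}(P|_{\mathcal K})\ge d^{-2}.$$

Call a selected trial *singular* if this matrix has a singular value below $e^{-3H}$.

Draw $j=c'd$ selected trials independently. Call a draw *separated* if $x'$ has distance at least $c''/2$ from the span $W$ of the earlier points $x'$. The polynomial $\langle P_W^\perp x',\cdot\rangle\langle x',\cdot\rangle^{p_i-2}$ vanishes on $W$. So by (G1), each entry of $\Xi(x')$ at a separated draw has conditional variance at least $c$. By (G5), the draw is singular with conditional probability at most $e^{-H}/8$.

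Suppose now that a quarter of the selected trials are singular. By (3) and $k^{1.3}\ll d$, all $j$ draws are then singular and separated with probability at least $8^{-j}$. Hence this situation has probability at most $e^{-jH}$. It is negligible because $dH\ge k^{3/2}$.

At a selected trial that is not singular, $\nabla F(x)|_{x^\perp}$ has inverse of norm at most $e^{4H}$. By (G2) and (G6), Newton's method produces a certified point. Among $e^{k^{4/3}}$ trials such a trial occurs, outside a negligible event. This proves Theorem 2 under (A1).

### 4.5 The case of few spare dimensions

Assume (A2). Put

$$M_0=\ell^{200},\quad a=M_0^{20},\quad M=a^3,\quad k_1=M^{C_1},\quad k_2=k_1^2,\quad k_3=k_2^{C_2},$$

where first $C_1$ and then $C_2$ are chosen large. We write $A\lesssim B$ if $A\le M^CB$ with $C$ independent of $C_1$ and $C_2$. Note that $\log k_3=O(\log\ell)=o(H)$. Take $\sigma_1=1/\ell$ and $\sigma_2=k_2^2/\sqrt d$, and let $h_1=h_0+\sigma_1h_*$.

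**First stage.** Run iteration (K) in $\mathcal F_0=x_0^\perp$ until the first $T$ with $d\epsilon_T\le k_1$. Then $T=O(\ell)$ and $cd\delta_t\le K_t\lesssim d\delta_t$. We make two modifications.

*Rounding.* Let $\iota=d^{-C}$ with $C$ large. Add $\iota\gamma_t'$ to the first equation in (2), where $\gamma_t'$ is standard Gaussian. Round $s_t$ and $a_t$ to multiples of $\iota$, and let $\Delta_{t+1}$ be $v_t$ rescaled to the prescribed length. Lemmas 4, 5 and 6(a) persist, with $|S_t(f(x_t)-b_t-w_t)|\le d^{-10}$.

*Steering.* Let $\bar h(x)=\mathrm{diag}(p_i^{-1/2})h_1(x/|x|)$, and define $\bar h_0,\bar h_*$ likewise. From the first time at which $\epsilon_t\le1/a$, observe $o_t=\bar h(x_t)+\sqrt{\delta_t}\,\gamma_t''$, with $\gamma_t''$ standard Gaussian. Replace $\gamma_t$ by $\gamma_t+\phi_t$, where

$$\phi_t=\bar s_t^{-1}\big(\eta_t\nabla\bar h_0(x_t)R_t\big)^{+}o_t .$$

If $|\phi_t|>a$, use $\phi_t=0$ instead.

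**Lemma 8.** *An event of probability at most $e^{-4Ta^2}$ without steering is negligible with steering. With steering, $|\bar h(x_T)|\le a\sqrt{\delta_T}$ outside a negligible event.*

We now rescale around $x_T$. Let $S=\mathrm{diag}(\chi_i''(q_T))^{-1/2}$ and $\Lambda=\sum_{i\le m}(p_i-1)/\varrho_T$, so that $cd\le\Lambda\lesssim d$. For $y\in x_0^\perp$ put

$$\tilde f(y)=\Lambda Sf(x_T+y/\sqrt\Lambda),\qquad\tilde h(y)=\sqrt\Lambda\,\mathrm{diag}(\varrho_T^{-p_i/2})\,h(x_T+y/\sqrt\Lambda),\qquad\mathcal J=\nabla\tilde f(0).$$

Let $V_o=\mathrm{span}\{e_t:d\epsilon_t\ge k_3\}$, with projection $P_o$. It contains all but $o(H)$ of the directions $e_t$. The next lemma shows that the Hessian along $V_o$ has little effect.

**Lemma 9.** *There are Hilbert norms $\|\cdot\|_X\ge|\cdot|$ on $x_0^\perp$ and $\|\cdot\|_Y\le|\cdot|$ on $\mathbb R^m$, determined by $(v_t,\zeta_t,s_t,a_t)_{t<T}$, $x_0$, $\Delta_1$ and $J_T|_{\mathcal F_T}$, with the following properties. Without steering, with probability $1-e^{-M}$, they are within a factor $d^C$ of the Euclidean norms, and:*

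*(a) $\mathbb E\|g\|_Y^2\lesssim k_2$ and $\mathbb E\|g\|_{X^*}^2\lesssim k_2$ for standard Gaussian $g$. Also $\|e_T\|_X\le2$ and $\|P_ov\|_X\le\|v\|_X$.*

*(b) $\|v\|_X\lesssim\|\mathcal Jv\|_Y/k_2+|v|$ and $\|\zeta\|_{Y^*}\lesssim\|\mathcal J^{\mathsf T}\zeta\|_{X^*}/k_2+|\zeta|$ for all $v,\zeta$.*

*(c) As maps $X\times X\to Y$, we have $\|\nabla^2\tilde f(0)\|\lesssim\sqrt{k_2}$, and $\|\nabla^2\tilde f(y)-\nabla^2\tilde f(0)\|\le d^{-1/3}$ for $\|y\|_X\le k_2$.*

*(d) $|P_ov|\lesssim\sqrt{k_2/k_3}\,\|v\|_X$ and $\|\nabla^2\tilde f(0)[P_o\,\cdot,\cdot]\|\lesssim k_2/\sqrt{k_3}$.*

**Second stage.** On $\mathcal F^\circ=V_o\oplus\mathcal F_T$, of dimension $m+k-o(H)$, define

$$\hat f(y)=\tilde f(0)+J^\circ y+Q[y,y],\qquad J^\circ=\sqrt\Lambda\,S\,(J_{T-1}P_o+J_TP_{\mathcal F_T}).$$

On $\mathcal F_T\times\mathcal F_T$ take $Q=\frac12\nabla^2\tilde f(0)$, which the first stage has not revealed. Fill the other entries of $Q$ with independent Gaussians, so that each $Q_i[y,y]$ has covariance $\langle y,y'\rangle^2/2$.

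After $o(H)$ preliminary steps, described in the proof of Lemma 10, make $\sqrt k$ mutually orthogonal runs of type (Q) on $\hat f$. Stop each when $\delta_t\le1/k_3$. Choose an endpoint $y$ uniformly, and output the normalization $x$ of $x_T+y/\sqrt\Lambda$. Newton's method is run from $x_T+y/\sqrt\Lambda$ in $x_0+x_0^\perp$.

**Lemma 10.** *Outside a negligible event, at least $3/4$ of the endpoints satisfy*

$$\|y\|_X\lesssim\sqrt{k_1},\qquad\|\tilde f(y)\|_Y\le2k_2^2/\sqrt{k_3}.$$

*At these endpoints $\nabla\tilde f(y):X\to Y$ has a right inverse of norm $\lesssim1$, and $\|v\|_X\lesssim|v|$ on its $k$-dimensional kernel $\mathcal K$.*

**Proof of Theorem 2 under (A2).** Without steering, $h_1$ is independent of the norms. Lemmas 8 and 9(a) thus give $\|\nabla\tilde h_1(0)\|_{X\to\ell^2}\lesssim\sqrt{k_2}$ outside a negligible event. By (G2), $\|\nabla^2\tilde h_1\|\lesssim1$. At an endpoint as in Lemma 10, Lemma 8 now gives

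$$|h_1(x)|\le\sigma_2,\qquad\|\nabla\tilde h_1(y)\|_{X\to\ell^2}\lesssim\sqrt{k_2}.$$

Call a trial *good* if it is aligned and has these properties and those of Lemmas 9 and 10. By Markov's inequality, outside a negligible event a trial is good with conditional probability at least $1/2$.

*Derivatives.* Make $j=M_0$ trials, and after each one reveal $\nabla h_*(x)|_{\mathcal K}$. Given $f$ and $h_0$, this is an adaptive sequence of linear observations of $h_*$ and the noises $\gamma_t''$.

Let $W$ be spanned by all points and kernels of the earlier trials. Suppose that the current trial has $\mathrm{dist}(x,W)\ge c''$ and $|y|\lesssim\sqrt{k_1}$. For $r\perp x$ consider the polynomial

$$\psi_r=\langle r,\cdot\rangle\,\langle P_W^\perp x,\cdot\rangle\,\langle x,\cdot\rangle^{p_i-2}.$$

It has norm at most $|r|$, vanishes on $W$, and has gradient $|P_W^\perp x|^2r$ at $x$. Along the current trial, $|\psi_r(x_t/|x_t|)|\lesssim|r|\sqrt{\delta_t}$.

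So we may add $\psi_r$ to one row of $h_*$, and change the $\gamma_t''$ by a vector of norm $\lesssim|r|$, without changing any observation. By (G1), the rows of $\nabla\tilde h_1(y)|_{\mathcal K}$ are conditionally independent with covariance $\gtrsim I$. Here we used that $|P_x^\perp v|\ge c|v|$ for $v\perp x_0$.

By (G5), for a suitable $C$, the event

$$\sigma_{\min}(\nabla\tilde h_1(y)|_{\mathcal K})\le M^{-C} \tag{4}$$

has conditional probability at most $1/100$. As in Section 4.4, (3) implies that the trials which are good and satisfy (4) have mass below $1/4$, except with probability $(8/100)^j$.

*Values.* Apply Lemma 7 to the good trials that violate (4), with $\mathsf c=h_1(x)/\sigma_2$. We obtain trials of mass at least $e^{-k^{1.3}}/4$ with $|\tilde h(y)|\le1/k_3$.

The trials with $\|\nabla G(x)|_{\mathcal K}\|>d^{1/4}$ have expected mass at most $e^{-d^{1/3}}$, so we may discard them. On the rest, $\sigma_{\min}(\nabla\tilde h(y)|_{\mathcal K})\gtrsim1$, and (G2) gives $\|\nabla\tilde h(y)\|_{X\to\ell^2}\lesssim k_2^2$.

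Together with Lemma 10, this shows that the derivative of $(\tilde f,\tilde h):X\to Y\oplus\ell^2$ has inverse of norm at most $k_2^C$. The second derivative is at most $k_2^C$, and the residual is at most $k_2^C/\sqrt{k_3}$. For large $C_2$, (G6) applies and Newton's method produces a certified point. Such a trial occurs among the $e^{k^{4/3}}$ trials, outside a negligible event. ∎

### 4.6 Proof of the lemmas

#### 4.6.1 Proof of Lemma 4

The case $t=1$ is a direct covariance computation. For $t\ge2$, expand $\Phi$ in monomials in an orthonormal basis that extends $e_1,\dots,e_t$. Everything in $\mathcal G_t$ involves only coefficients of degree at most one in $\mathcal F_{t-1}$. The quantities $A_t$ and $n_t$ involve disjoint sets of coefficients of degree at least two in $\mathcal F_{t-1}$. By (G1) they are fresh and independent.

In row $i$, the entries of $(J_t-J_{t-1})|_{\mathcal F_t}$ have variance $\chi_i'(q_t)-\chi_i'(q_{t-1})$, and

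$$\mathrm{Var}(n_{t,i})=\int_0^{\delta_t}\big(\chi_i'(q_{t-1}+u)-\chi_i'(q_{t-1})\big)\,du .$$

The integrand is a polynomial in $u$ with non-negative coefficients and degrees between $1$ and $p-1$. Hence $\mathrm{Var}((S_tn_t)_i)\in[\delta_t^2/p,\delta_t^2/2]$.

The direction $e_t$ depends on $A_{t-1}$ only through $A_{t-1}^{\mathsf T}\beta_{t-1}$. So $(I-\beta_{t-1}\beta_{t-1}^{\mathsf T})A_{t-1}e_t$ is fresh, and independent of the other columns. Its contribution to $\mathrm{Cov}(S_tw_t)$ is at most $\delta_{t-1}\delta_t\le2\delta_t^2$.

For the last claim, extend each $A_s$ from $\mathcal F_s$ to $\mathcal F_0$ by independent Gaussians. The extended matrices are i.i.d. ∎

#### 4.6.2 Proof of Lemma 5

Drop the index $t$. Write $w$ for $S_tw_t$, and put $g_1=A^{\mathsf T}\beta$ and $g=g_1+\gamma$. Solving (2) gives

$$v=-RB^{\mathsf T}w-s\eta Rg,\qquad\eta\zeta=z(z+BB^{\mathsf T})^{-1}w-s\eta BRg.$$

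Regularity gives $\mathrm{tr}R\asymp z\,\mathrm{tr}R^2\asymp\theta/\delta$, while $\|R\|\le\theta/(\delta K)$. By concentration of Gaussian quadratic forms, with probability $1-Ce^{-cK}$,

$$|RB^{\mathsf T}w|^2\le C\theta\delta,\qquad|z(z+BB^{\mathsf T})^{-1}w|^2\le C\delta^2K,\qquad|\eta BRg|^2\le CK,$$

$$|\eta Rg|^2=(2\pm0.01)\,z\,\mathrm{tr}R^2,\qquad g_1^{\mathsf T}Rg\asymp\mathrm{tr}R .$$

These constants do not depend on $\theta$ or $\kappa$. Since $\delta_{t+1}/\delta_t\in[1/2,2]$, a small $\theta$ gives the claims on $s$ and $\eta\zeta$.

The main term of $a_t$ is $-\sqrt\delta\,s\eta\,g_1^{\mathsf T}Rg\asymp-\delta\sqrt K$. The other terms of $a_t+\langle\beta,\eta\zeta\rangle$ are

$$-\sqrt\delta\langle g_1,RB^{\mathsf T}w\rangle,\qquad\langle\beta,z(z+BB^{\mathsf T})^{-1}w\rangle,\qquad-s\langle\beta,\eta BRg\rangle.$$

By Gaussian tail bounds, each is at most a tenth of the main term in absolute value, with probability $1-Ce^{-cK}$.

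Put $u_t=|S_tb_t|$ and $r_t=\delta_t\sqrt{K_t}$. We have shown that

$$u_{t+1}^2\le(u_t-\xi r_t)^2+Cr_t^2\qquad\text{for some }\xi\in[c,C].$$

For large $C_*$, the bound $u_t\le C_*r_t$ therefore gives $u_{t+1}^2\le(C_*^2-cC_*)r_t^2$.

In both instances $\delta_{t+1}\ge(1-\kappa)\delta_t$ and $K_{t+1}\ge(1-\kappa)K_t$. In case (K) the latter holds because $\log\varphi(((1+\epsilon)^{p_i-1}-1)/\theta)$ has derivative at most one in $\log\epsilon$. A small $\kappa$ completes the proof. ∎

#### 4.6.3 Proof of Lemma 6

We first record a criterion. Let $K(x)$ be positive, increasing and concave. Suppose that $\mathcal N_B(xK(x))\asymp K(x)$ at $x$ and at $x'=x/C_0$, for a large constant $C_0$. Then $B$ is $(xK(x),K(x))$-regular. Indeed, with $z=xK(x)$ and $z'=x'K(x')$, the number of eigenvalues below $z$ is at least

$$\mathcal N_B(z')-2(z'/z)\,\mathcal N_B(z)\ge(c-C/C_0)K(x')\ge c'K(x).$$

(a) By Lemma 4, $B_t$ is a restriction to codimension $t$ of a matrix with independent entries. Their variance in row $i$ is $1/\mu_i$, where $\mu_i=((1+\epsilon_t)^{p_i-1}-1)/\delta_t$. Apply Lemma 11(b) and the criterion with $x=\delta_t/\theta$.

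(b) By (a) and Lemma 5, $|S_Tf(x_T)|\le C\delta_T\sqrt d$. Hence $|f(x)|\le Cp\,\delta_T\sqrt d\le e^{-10H}$ for a suitable $T=O(H)$.

The matrix $J=\mathrm{diag}(p_i^{-1/2})\nabla f(x)|_{\mathcal F_T}$ is a restriction of a standard Gaussian matrix. Apply Lemma 11(b) to a square submatrix, with $K(x)$ a small multiple of $k$. This gives $\mathcal N_{J^{\mathsf T}}(1/d)\le k/64$. The columns along $E$ are fresh standard Gaussians, so Lemma 13 applies.

(c) Apply Lemma 12 to a square submatrix with $\eta_*=\sqrt k$. At the times and scales used by the iteration it gives $\mathcal N_{B_t}(z)\asymp k+\sqrt z$. The criterion with $K(x)=k+x$ yields regularity, and Lemma 5 applies at every step.

At the end, $J=J_T|_{\mathcal F_T}$ has $\mathcal N_{J^{\mathsf T}}(k)\le C\sqrt k+H$. The columns along $E$ are fresh, with variance $q_T\ge1$. Apply Lemma 13. ∎

#### 4.6.4 Proof of Lemma 7

Put $B=k^{5/4}$, $\lambda=cd^{0.9}$ and $\tau=d^{-0.19}$. Let $\hat u=P_Lx/|P_Lx|$, and let $q=\langle\hat u_1,\hat u_2\rangle$ for two trials. The coordinates of $G(x)$ have variance in $[c,1]$, and their correlations between two trials are at most $q^2$ in absolute value.

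Alignment gives $\hat u=u+r$ with $|r|\le Cd^{-0.05}$. Therefore

$$|q|\le|\langle u_1,\hat u_2\rangle|+|\langle r_1,u_2\rangle|+Cd^{-0.1}.$$

For independent trials, the first two terms are sub-Gaussian with variance $Cd^{-0.9}$. Since $kH\le d^{0.702}$,

$$\iint e^{\lambda q^2}d\nu\,d\nu\le e^{CkH+Cd^{0.7}}\le e^{\lambda\tau}.$$

With $J=20H$, write $G=\sum_{j\le J}\sqrt3\,2^{-j}G_j+2^{-J}G_\infty$ using independent copies of $G$. Put $\mathsf c_j=\mathsf c+\sum_{i\le j}\sqrt3\,2^{-i}G_i(x)$.

We construct probability measures $\nu_0=\nu,\nu_1,\dots,\nu_J$ such that $\nu_j$ is supported on $\{|\mathsf c_j|\le2^{-j}\sqrt B\}$ and

$$\frac{d\nu_{j+1}}{d\nu_j}\le e^{CB},\qquad I_j:=\iint e^{(\lambda-CjB)q^2}d\nu_j\,d\nu_j\le e^{\lambda\tau+C'j(1+B\tau)}. \tag{5}$$

Since $HB\le d^{0.872}\ll\lambda$, we always have $\lambda-CjB\ge\lambda/2$ and $I_j\le e^{2\lambda\tau}$.

Given $\nu_j$, let $Y$ be the indicator of

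$$|2^{j+1}\mathsf c_j/\sqrt3+G_{j+1}(x)|\le\sqrt B/4,$$

divided by its probability. This probability is at least $e^{-CB}$, so (G4) gives $\mathbb EY_1Y_2\le e^{CBq^2}$. By Jensen's inequality, $\mathcal Z=\int Y\,d\nu_j$ satisfies $\mathbb E\mathcal Z^2\le\Gamma:=e^{CB\tau}$.

By the Paley–Zygmund and Markov inequalities, there is a set of fields of Gaussian measure at least $1/(8\Gamma)$ on which

$$\mathcal Z\ge\tfrac12,\qquad\iint Y_1Y_2\,e^{(\lambda-C(j+1)B)q^2}d\nu_j\,d\nu_j\le8\Gamma I_j .$$

By Gaussian isoperimetry, outside a negligible event we can write $G_{j+1}=G'+g$, with $G'$ in this set and $g$ of squared Cameron–Martin norm at most $Ck^{3/2}$.

Let $\nu'=Y\nu_j/\mathcal Z$, evaluated at $G'$. Its exponential moment bound gives $\iint q^4\,d\nu'd\nu'\le C\tau^2$. Bounding the covariance operator on $L^2(\nu')$ by its Hilbert–Schmidt norm,

$$\int|g(x)|^2d\nu'\le Ck^{3/2}\tau\le B/32 .$$

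Thus $\{|g(x)|\le\sqrt B/4\}$ has $\nu'$-mass at least $1/2$. Conditioning $\nu'$ on it defines $\nu_{j+1}$, which has the required support and satisfies (5).

Finally, $\int|G_\infty|^2d\nu_J\le Ck^{3/2}$ outside a negligible event. Half of $\nu_J$ then lies in $\{|\mathsf c+G(x)|\le e^{-10H}\}$. The density of $\nu_J$ with respect to $\nu$ is at most $e^{CHB}\le\frac12e^{k^{1.3}}$. ∎

#### 4.6.5 Proof of Lemma 8

Steering shifts at most $T$ Gaussian vectors by predictable amounts of norm at most $a$. The likelihood ratio thus has second moment at most $e^{Ta^2}$. Cauchy–Schwarz gives the first claim.

Without steering, $h$ is independent of the iteration. The following bounds then hold at all steps with probability $1-e^{-4Ta^2}$, and so they persist with steering:

- regularity and the conclusions of Lemma 5;
- $\|\nabla\bar h_0R_t^{1/2}\|+\|\nabla\bar h_*R_t^{1/2}\|\le C\sqrt{\mathrm{tr}R_t}$ and $\sigma_{\min}(\eta_t\nabla\bar h_0R_t)\ge c\sqrt{\mathrm{tr}R_t}$, because $K_t\gg M$;
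- $|\bar h(x_{t+1})-\bar h(x_t)-\nabla\bar h(x_t)\Delta_{t+1}|\le aM_0\delta_t$, because each coordinate of this remainder is Gaussian with variance at most $Cp\delta_t^2$.

When steering begins, $|\bar h(x_t)|\le\sqrt{M_0}\le a^{2/3}\sqrt{\delta_t}$ outside a negligible event. Suppose inductively that $|\bar h(x_t)|\le a^{2/3}\sqrt{\delta_t}$. Then $|\phi_t|\le Ca^{2/3}$, so the shift is used.

The shift contributes $-(s_t/\bar s_t)o_t+O(\sigma_1|o_t|)$ to $\nabla\bar h(x_t)v_t$. The other contributions come from the fresh Gaussians $w_t$, $A_t^{\mathsf T}\beta_t$ and $\gamma_t$. By the second bullet they have norm at most $C\sqrt{M_0\delta_t}$ outside a negligible event. Since $\delta_t\le C/a$,

$$|\bar h(x_{t+1})|\le\tfrac14|\bar h(x_t)|+a^{0.6}\sqrt{\delta_t}\le a^{2/3}\sqrt{\delta_{t+1}} .$$

This closes the induction. ∎

#### 4.6.6 Proof of Lemma 9

Let $\bar S=\mathrm{diag}(p_i\varrho_T^{p_i-1})^{-1/2}$. The quantities $S\bar S^{-1}$, $\Lambda/d$ and their inverses are $\lesssim1$. We may therefore prove the lemma with $\bar S,d$ in place of $S,\Lambda$, and afterwards transport and rescale the norm $Y$.

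*Step 1: conditioning on the trajectory.* The rounded sequence $(s_t,a_t)$ takes at most $e^{CT\ell}$ values on the event of Lemma 5. Fix one value, and run the iteration with these numbers. Given $x_0$ and $\Delta_1$, the trajectory $(v_t,\zeta_t)_{t<T}$ then determines all $x_t,b_t,\beta_t$. We need only consider trajectories satisfying the bounds of Lemma 5.

Given $f$ and the earlier steps, $(\gamma_t,\gamma_t')$ is an affine bijective function of $(v_t,\zeta_t)$. Its determinant is a constant times $\det(z_t+B_t^{\mathsf T}B_t)$.

For a fixed trajectory, the equations (2) are linear in $(f,\gamma,\gamma')$. Let $\mathbb P_*$ be the Gaussian law conditioned on them. By Bayes' rule, the law given the trajectory is $\mathbb P_*$ reweighted by

$$\Theta=\prod_t\det(z_t+B_t^{\mathsf T}B_t).$$

*Step 2: the law $\mathbb P_*$.* Its covariance is dominated by the unconditioned one. To bound its mean, split the equations into groups. Group $t$ contains the first equation of step $t$ and the $e_{t+1}$-components of the second equations of steps $s\le t$. A last group contains the components along $\mathcal F_T$, and is homogeneous.

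By the proof of Lemma 4, different groups involve orthogonal functionals, and $w_t$ is orthogonal to the other functionals of its group. Group $t$ is solved by

$$S_tw_t=\eta_t\zeta_t,\qquad\langle\gamma_t,e_{t+1}\rangle=-\eta_t|v_t|/s_t,$$

with all its other functionals zero. This solution has squared norm at most $CpK_t$, and the conditional mean is the solution of least norm. Hence

$$\mathbb E_*f=\sum_t\bar f_t,\qquad\|\bar f_t\|\lesssim\sqrt{d\delta_t}, \tag{6}$$

where $\bar f_t$ depends only on the projection on $\mathrm{span}(x_0,e_1,\dots,e_{t+1})$.

*Step 3: removing the weight.* The last group imposes the same $T-1$ conditions on every column in $\mathcal F_T$. Under $\mathbb P_*$, each $B_t$ can thus be coupled with an unconditioned Gaussian matrix so that the difference has rank $O(T)$. With probability at least $3/4$, all these matrices have norm at most $d^C$, and then each log-determinant changes by $O(T\ell)$.

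By Lemma 11(a), there is a deterministic $\bar\Theta$ with $\mathbb P_*(\Theta\ge\bar\Theta e^{-M^2})\ge1/2$. By the same lemma and Lemma 4, the actual iteration has $\Theta\le\bar\Theta e^{M^2}$ with probability $1-e^{-2M}$. It therefore suffices to prove (a)–(d) with $\mathbb P_*$-probability $1-e^{-M^3}$.

*Step 4: the norms.* For a unit $v\in\mathcal F_T$, take the covariances of $\mathcal Jv$ with the $T-1$ conditions on column $v$. These vectors do not depend on $v$. Let $U$ be their span, and let $V=\mathrm{span}(e_1,\dots,e_T)$.

The block $\mathcal J_c=P_U^\perp\mathcal J|_{\mathcal F_T}$ is independent of all the equations. Under $\mathbb P_*$ it has i.i.d. $\mathsf N(0,d)$ entries and is independent of the other blocks of $\mathcal J$.

For $v=\sum v_se_s+v_c$ with $v_c\in\mathcal F_T$, and $w=w_U+w_c$ with $w_c\perp U$, define

$$\|v\|_X^2=\sum_s\Big(1+\frac{d\delta_s}{k_2}\Big)v_s^2+\frac{\langle v_c,(\mathcal J_c^{\mathsf T}\mathcal J_c+k_2^2)^{1/2}v_c\rangle}{k_2},$$

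$$\|w\|_Y^2=|w_U|^2+k_2\langle w_c,(\mathcal J_c\mathcal J_c^{\mathsf T}+k_2^2)^{-1/2}w_c\rangle .$$

By Lemma 11(b) and the criterion of Section 4.6.3, $\mathcal J_c$ has $\asymp r$ singular values below $r$, for $k_2\le r\le d$. This gives (a) and the first part of (d).

*Step 5: the block $\mathcal C=P_U^\perp\mathcal J|_V$.* We claim that

$$\sum_{s\le T-2}d\delta_s\,v_s^2\lesssim|\mathcal Cv|^2/d+|v|^2\qquad\text{for all }v\in V. \tag{7}$$

Fix $v$ and $2\le t<T$ with $\epsilon_t\le1/p$. Let $r$ be the component of $\sum_{s<t}v_se_s$ orthogonal to $x_{t-1}$. Then $|r|^2\ge c\sum_{s<t}v_s^2$.

Add the polynomial $\langle r,\cdot\rangle\langle e_{t+1},\cdot\rangle\langle x_t,\cdot\rangle^{p_i-2}$ to $f_i$. This changes none of the functionals $J_{s-1}e_{s+1}$, $J_se_{s+1}$, $n_s$, $w_1$ that enter the first equations. It changes $\nabla f_i(x_T)v$ by $|r|^2\sqrt{\delta_{t+1}}\,\varrho_t^{p_i-2}$, and $(\varrho_t/\varrho_T)^p\ge c$.

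Apply (G1) and take the best $t$. Given those functionals, the coordinates of $\mathcal Jv$ are independent, with variance $\gtrsim\sum_{s\le T-2}d\delta_sv_s^2$. The second equations along $V$ and the projection $P_U^\perp$ remove only $O(T^2)$ dimensions. So at least $d/2$ eigenvalues of $\mathrm{Cov}_*(\mathcal Cv)$ obey the same bound.

Thus (7) holds for a fixed $v$ with probability $1-e^{-cd}$. A $d^{-C}$-net of the unit sphere of $V$ proves the claim.

*Step 6: proof of (b).* Let $P$ project on the left singular vectors of $\mathcal J_c$ with singular value at most $k_2$. The singular bases are Haar distributed and independent of $\mathcal C$, and $k_2\gg M^3$. Uniformly over $v_V\in V$, therefore,

$$|P\mathcal Cv_V|^2\ge\frac{ck_2}{d}|\mathcal Cv_V|^2,\qquad\|\mathcal Cv_V\|_Y^2\le\frac{Ck_2\ell}{d}|\mathcal Cv_V|^2 .$$

Let $v=v_V+v_c$ and $\Sigma=\|\mathcal Jv\|_Y/k_2+|v|$. Applying $P$ to $P_U^\perp\mathcal Jv=\mathcal Cv_V+\mathcal J_cv_c$ gives $|P\mathcal Cv_V|\le2k_2\Sigma$. With (7), this yields $\|v_V\|_X\lesssim\Sigma$ and $\|\mathcal Cv_V\|_Y\lesssim k_2\Sigma$.

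In the singular basis we also have

$$\|v_c\|_X^2\le\|\mathcal J_cv_c\|_Y^2/k_2^2+|v_c|^2\lesssim\Sigma^2 .$$

The second inequality in (b) follows from the same argument for $\mathcal J^{\mathsf T}$. It needs no analogue of (7), because $U$ carries the Euclidean norm.

*Step 7: derivatives.* Split $f$ into its mean, its regression on $\mathcal J_c$, and a centered remainder independent of $\mathcal J_c$. We bound $\bar S\nabla^jf(x_T)$, for $j=2,3$, on the unit ball of $X$.

- For the remainder, (G3) and (a) give $\lesssim\sqrt{k_2}$.
- Row $i$ of the regression is a multiple of $(\mathcal J_cP_{\mathcal F_T}\,\cdot)_i\langle x_T,\cdot\rangle^{p_i-1}$. Since $\|\mathcal J_c\|\le Cd$, we have $|\mathcal J_cv_c|/\sqrt d\le C\sqrt{k_2}\,\|v_c\|_X$. This again gives $\lesssim\sqrt{k_2}$.
- The projection of a unit vector of $X$ on $\mathrm{span}(e_1,\dots,e_{t+1})$ has length at most $C(1+d\delta_t/k_2)^{-1/2}$. Using this in one argument, (6) gives $\lesssim\sqrt{k_2}$ for each $\bar f_t$.

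Composing another argument with $P_o$ gains a factor $\sqrt{k_2/k_3}$ in all three bounds. This proves (d).

Finally, $\nabla^3\tilde f$ carries an extra factor $d^{-1/2}$. By (G2), applied under the actual law, $\nabla^4\tilde f$ has Euclidean norm $\lesssim d^{-1/2}$. Taylor's formula gives (c). ∎

#### 4.6.7 Proof of Lemma 10

*Comparison of $\tilde f$ and $\hat f$.* Every term of $Q-\frac12\nabla^2\tilde f(0)$ has $P_o$ in one argument. The true entries are bounded by Lemma 9(d), and the artificial ones by (G3). Also,

$$(J^\circ-\mathcal J)|_{\mathcal F^\circ}=\big(\nabla\tilde f(-\sqrt\Lambda\,\Delta_T)-\nabla\tilde f(0)\big)P_o .$$

Hence, for $y\in\mathcal F^\circ$ with $\|y\|_X\le k_1^{0.6}$,

$$\|\tilde f(y)-\hat f(y)\|_Y+\|(\nabla\tilde f(y)-\nabla\hat f(y))|_{\mathcal F^\circ}\|_{X\to Y}\le k_2^2/\sqrt{k_3}. \tag{8}$$

On this ball both Jacobians differ from $\mathcal J$ by $\lesssim k_1^{1.6}$, which is much less than $k_2$. So Lemma 9(b) holds for $\nabla\tilde f(y)$, and its first half holds for $\nabla\hat f(y)$ on $\mathcal F^\circ$.

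*Preliminary steps.* Up to $O(k+T)$ columns, $J^\circ$ is a square matrix with independent entries of variance $1/\mu_i$, where $\sum\mu_i=1$ and $\mu_i\le p/m$. By Lemma 11(b), $\mathcal N_{J^\circ}(z)\asymp\sqrt z$ for $M\le\sqrt z\le k_2$.

Put $\delta^\circ=\Lambda\delta_T$, so that $ck_1\le\delta^\circ\lesssim k_1$. We have $\hat f(0)=b+w$, where $|b|\le C(\delta^\circ)^{3/2}$. By Lemma 4, $w$ is conditionally Gaussian with covariance at most $3(\delta^\circ)^2I$, independently of $J^\circ$, $Q$ and the norms. We remove $w$ first, so that the runs do not share it.

Fix $\sqrt z=C\delta^\circ$ with $C$ large. Let $B$ be the current Jacobian of $\hat f$, restricted to the complement of the preliminary steps taken so far. Move by

$$v=-(z+B^{\mathsf T}B)^{-1}B^{\mathsf T}w .$$

If $\mathrm{Cov}(w)\preceq3\delta^2I$, the bounds of Section 4.6.2 give $|v|^2\le\delta^2/(4\delta^\circ)$. The vector $b$ changes by at most $C\delta z^{1/4}$, and the new noise is the fresh vector $Q[v,v]$.

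The Jacobian follows a matrix Brownian motion at predictable times. Lemma 12 with $\eta_*=M$ therefore preserves the estimate on $\mathcal N$ for $M\le\sqrt z\le k_2/2$. After $O(\log\ell)$ steps the noise has norm below one, and we absorb it in $b$. All failures so far are negligible.

*The runs.* Start the runs from this point, with $\delta_1$ a large multiple of $\delta^\circ$. Each sees a fresh restriction of $Q$, and by Lemma 6(c) it succeeds with conditional probability $1-e^{-ck}$. So at least $3/4$ of the $\sqrt k$ runs succeed, outside a negligible event. By Lemma 9(a), we may also assume that every noise vector with covariance at most $3\delta^2I$ has $\|w\|_Y\lesssim\delta\sqrt{k_2}$.

Each step $v$ leading to a successful endpoint has $|v|\lesssim\sqrt{k_1}$. At an earlier point $y'$, the vector $\nabla\hat f(y')v$ is either zero or $-w$ plus a vector of length $\lesssim k_1^{3/2}$. Lemma 9(b) and induction give $\|v\|_X\lesssim\sqrt{k_1}$. Hence $\|y\|_X\lesssim\sqrt{k_1}$.

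At the endpoint, $\|\hat f(y)\|_Y\lesssim\sqrt{k_2}/k_3$, and (8) gives the bound on $\tilde f(y)$. The bound on $\mathcal K$ is Lemma 9(b).

*The right inverse.* Given $\zeta$, Lemma 6(c) provides $v\in\mathcal F^\circ$ with $\nabla\hat f(y)v=\zeta$ and $|v|\le C|\zeta|$. Then $\|v\|_X\lesssim|\zeta|$. Pairing with $\zeta$ and using (8),

$$|\zeta|\lesssim\|\nabla\tilde f(y)^{\mathsf T}\zeta\|_{X^*}+\frac{k_2^2}{\sqrt{k_3}}\|\zeta\|_{Y^*}.$$

Insert this in the second half of Lemma 9(b). We get $\|\zeta\|_{Y^*}\lesssim\|\nabla\tilde f(y)^{\mathsf T}\zeta\|_{X^*}$, which is the claim by duality. ∎

## 5 Proof of Theorem 1 and Corollary 3

Corollary 3 is Theorem 2 with $k=d^{0.68}$. We now prove Theorem 1.

**Removing the randomness.** Let $\tau=N^Ce^{k^{4/3}}$ bound the time of the routine. By Ben-Or's theorem [Ben83], if all inputs but one are fixed, the set on which it succeeds has at most $2^{C\tau}$ connected components.

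Round the first coefficient of $F$, and each of the at most $\tau$ Gaussians drawn, down to a multiple of $2^{-b}$, where $b=C'\tau$. Changing these inputs one at a time shows that the success probability changes by at most $e^{-\tau}$.

The binary digits of the first coefficient after the $b$-th are within $C2^{-b}$, in total variation, of fair bits independent of the rounded system. From $\tau^{O(1)}$ of these digits we simulate the rounded Gaussians with error $e^{-\tau}$. We give up if the coefficient exceeds $2^\tau$ in absolute value.

A point certified for the rounded system satisfies (1) for $F$. We thus have a deterministic routine $\mathcal A_k$ that runs in time $N^Ce^{Ck^{4/3}}$ and finds a point satisfying (1), except with probability $2e^{-ck^{3/2}}$.

**A complete solver.** The existence of a real solution of $s$ polynomial equations and inequalities of degree at most $p$ in $d$ variables can be decided in $(sp)^{O(d)}$ operations [Ren92]. Use this to decide whether $F$ has a zero on the sphere. If it does, bisect $[-1,1]^d$ repeatedly, always keeping a box that contains such a zero. Stop when the normalized center satisfies (1).

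Let $\sigma_*$ be the least singular value of $\nabla F(x)|_{x^\perp}$ over all real zeros $x$. The number of bisections is at most $Cd\log(2+dp\|F\|+1/\sigma_*)$. Let $W$ be an $n\times n$ standard Gaussian matrix. By the Kac–Rice formula, Cauchy–Schwarz and (G5),

$$\mathbb P(\sigma_*\le s)\le2\prod_i\sqrt{p_i}\;\frac{\mathbb E\big[|\det W|\,\mathbf 1_{\sigma_{\min}(W)\le s}\big]}{\mathbb E|\det W|}\le p^d\,d^C\sqrt s .$$

So the running time of the complete solver has $L^2$ norm at most $(dp)^{Cd}$.

**The algorithm.** If $d<d_0$ or $p>d^2$, use the complete solver. In the second case $N\ge p^{(d-1)/2}$, so in both cases its expected time is $N^{O(1)}$.

Otherwise let $k_{\min}=\ell^{1/2}$ if $p\le\ell^{100}$, and $k_{\min}=\ell^{64}$ if $p>\ell^{100}$. Run $\mathcal A_k$ for $k=k_{\min},2k_{\min},\dots$ up to $d^{0.68}$, and stop at the first point satisfying (1). If there is none, use the complete solver. Every answer is correct by construction.

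Since $N\ge\max(d,2^{\min(p,d-1)})$, we have $e^{k_{\min}^{4/3}}\le N$. The routine $\mathcal A_{2k}$ is run only if $\mathcal A_k$ fails. Applying Cauchy–Schwarz to the last stage, the expected time is at most

$$N^C+N^C\sum_ke^{C(2k)^{4/3}-ck^{3/2}}+(dp)^{Cd}e^{-cd^{1.02}} .$$

The sum is bounded by an absolute constant, and so is the last term because $p\le d^2$. This proves Theorem 1. ∎

## Appendix A Some useful tools

We use the following known facts.

**(G1)** [Bol14, BM11] Observe a standard Gaussian vector through adaptively chosen linear forms. Given the answers, its component orthogonal to those forms is still standard Gaussian. In particular, if all the forms vanish on $\psi$, any form $\lambda$ has conditional variance at least $\lambda(\psi)^2/|\psi|^2$.

**(G2)** [MS24, Section 2] With probability $1-Ce^{-cd}$, we have $\|\nabla^jF\|_{\rm op}\le Cp^j\sqrt{d\log p}$ on the unit ball, for $j\le4$. By Gaussian concentration, if $p\le d^2$ these norms are at most $d^C$ with probability $1-e^{-d^2}$. Both bounds extend to Gaussian systems with smaller covariance.

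**(G3)** Let $Z$ be a centered Gaussian $j$-linear form, $j\le4$, with $\mathbb EZ(u_1,\dots,u_j)^2\le\prod|u_i|^2$. Let $\Omega_i\preceq I$. The supremum of $Z$ over $u_i=\Omega_i^{1/2}u_i'$, $|u_i'|\le1$, exceeds $C\sum\sqrt{\mathrm{tr}\,\Omega_i}+t$ with probability at most $e^{-t^2/2}$. This follows from the Sudakov–Fernique inequality and concentration.

**(G4)** (Hypercontractivity.) Let $(g_i,g_i')$ be independent Gaussian pairs with correlations at most $r$ in absolute value. Then $\mathbb P(g\in A,\,g'\in A')\le[\mathbb P(g\in A)\,\mathbb P(g'\in A')]^{1/(1+r)}$.

**(G5)** [SST06] If $A$ is a fixed $k\times k$ matrix and $W$ is standard Gaussian, then $\mathbb P(\sigma_{\min}(A+W)\le s)\le2.35\,s\sqrt k$.

**(G6)** (Kantorovich.) Suppose that $\|\nabla\Phi(y)^{-1}\|\le\alpha$, that $\nabla\Phi$ is $\beta$-Lipschitz on the ball of radius $2\alpha\|\Phi(y)\|$ about $y$, and that $\alpha^2\beta\|\Phi(y)\|\le1/4$. Then Newton's method converges quadratically to a zero in that ball, where the inverse Jacobians have norm at most $2\alpha$.

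**Lemma 11.** *Let $B$ be $m\times(m+k_0)$, with $k_0\ge0$ and $m+k_0\le d$, and with independent entries of law $\mathsf N(0,1/\mu_i)$ in row $i$.*

*(a) For $z>0$, the quantity $\log\det(z+B^{\mathsf T}B)$ is within $u+C\ell$ of $\log\mathbb E\det(z+B^{\mathsf T}B)$ with probability at least $1-2e^{-u/4}$.*

*(b) Let $K(x)=k_0+\sum_i\varphi(x\mu_i)$. If $K(x)\ge C\ell$, then $\mathcal N_B(xK(x))\asymp K(x)$ with probability $1-Ce^{-cK(x)}$.*

*Proof.* Expand $\det(z+BB^{\mathsf T})$ in principal minors. Each minor is a constant times a product of independent $\chi^2$ variables with distinct degrees of freedom. Since $\mathbb E(\chi_j^2/j)^{-1/4}\le e^{C/j}$, convexity gives $\mathbb E(\det/\mathbb E\det)^{-1/4}\le d^C$. Markov's inequality, applied to both tails, proves (a).

The expected determinant is proportional to $\sum_jz^{j+k_0}\mathsf e_j/(j+k_0)!$, where the $\mathsf e_j$ are the elementary symmetric functions of $\mu$. By Newton's inequalities, $r_j=\mathsf e_{j-1}/\mathsf e_j$ is increasing. So, up to $O(\ell)$, the logarithm of this sum is a convex function of $\log z$ with derivative

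$$\bar{\mathcal N}(z)=k_0+\#\{j:(j+k_0)r_j\le z\}.$$

Now $\#\{j:r_j\le x\}$ is a mode of a sum of independent Bernoulli variables with means $\varphi(x\mu_i)$. It lies within one of the mean [Dar64]. Hence $|\bar{\mathcal N}(xK(x))-K(x)|\le2$.

The derivative of the random log-determinant in $\log z$ is $\mathcal N_B$, and $\mathcal N_B(z)\le\mathcal N_B(ez)\le e\,\mathcal N_B(z)$. Applying (a) at $z/e$, $z$ and $ez$, with $u=cK(x)$, proves (b). ∎

**Lemma 12.** *Let $J$ be square, with $\mathcal N_J(\eta^2)\asymp\eta$ for $M\le\eta\le M'$. Let $W_\tau$ be a standard matrix Brownian motion, and let $C\le\eta_*\le M$. With probability $1-M'^Ce^{-c\eta_*^2}$, we have $\mathcal N_{J+W_\tau}(\eta^2)\asymp\eta$ for all $\tau\le cM'$ and $\eta_*\le\eta\le M'/2$ such that $\eta\ge M$ or $\tau\ge CM$.*

*Proof.* Let $\Sigma=(J+W_\tau)(J+W_\tau)^{\mathsf T}$, $R=(\eta^2+\Sigma)^{-1}$ and $g=\mathrm{tr}R$. Follow the characteristic $d\eta/d\tau=-\eta g$. Itô's formula gives

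$$d(\eta g)=2\eta\,\mathrm{tr}(R^3\Sigma)\,d\tau+d\mathcal M,\qquad d\langle\mathcal M\rangle=4\eta^2\,\mathrm{tr}(R^4\Sigma)\,d\tau ,$$

with $\mathcal M$ a martingale. The drift is at most $2|d\eta|/\eta^2$, and the quadratic variation is at most $4|d\eta|/\eta^3$. Until $\eta$ reaches $\eta_*$, the quantity $\eta g$ therefore stays within a factor two of its initial value, with probability $1-2e^{-c\eta_*^2}$.

Take a union bound over starting points in $[M,M']$ with consecutive ratios $1+M'^{-4}$. For neighbors $\eta_1<\eta_2$ with $u=\log(\eta_2/\eta_1)\le0.3$,

$$du/d\tau=g(\eta_1)-g(\eta_2)\le3u\,g(\eta_2)=-3u\,\frac{d\log\eta_2}{d\tau}.$$

So $u\le1/M'$ as long as $\eta_2\ge\eta_*$.

The top characteristic stays above $M'/2$, and the bottom one reaches $\eta_*$ by time $CM$. Every $\eta$ in the statement is thus within a factor two of a controlled characteristic. ∎

**Lemma 13.** *Suppose that $\mathcal N_{J^{\mathsf T}}(\sigma^2)\le r/2$. Let $\Gamma$ have $4r$ columns and i.i.d. $\mathsf N(0,\nu^2)$ entries, independent of $J$. Then $\sigma_{\min}([J\,|\,\Gamma])\ge c\min(\sigma,\nu)$ with probability $1-Ce^{-cr}$.*

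*Proof.* Split the range into the $r$ lowest left singular directions of $J$ and their complement, with subscripts 1 and 2. Then $\|J_2^+\|\le1/\sigma$ and $\|J_2^+\|_{\rm F}\le\sqrt r/\sigma$. With the stated probability,

$$\|\Gamma_1^+\|\le C/(\nu\sqrt r),\qquad\|J_2^+\Gamma_2\|\le C\nu\sqrt r/\sigma .$$

Given $w$, set $u=\Gamma_1^+w_1$ and $v=J_2^+(w_2-\Gamma_2u)$. Then $Jv+\Gamma u=w$ and $|u|+|v|\le C|w|/\min(\sigma,\nu)$. ∎

## References

[BC11] P. Bürgisser and F. Cucker, On a problem posed by Steve Smale, *Ann. of Math.* 174 (2011).

[Ben83] M. Ben-Or, Lower bounds for algebraic computation trees, *STOC* (1983).

[BM11] M. Bayati and A. Montanari, The dynamics of message passing on dense graphs, with applications to compressed sensing, *IEEE Trans. Inform. Theory* 57 (2011).

[BMN17] R. Berthier, A. Montanari and P.-M. Nguyen, State evolution for approximate message passing with non-separable functions, arXiv:1708.03950.

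[Bol14] E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model, *Comm. Math. Phys.* 325 (2014).

[BP09] C. Beltrán and L. M. Pardo, Smale's 17th problem: average polynomial time to compute affine and projective solutions, *J. Amer. Math. Soc.* 22 (2009).

[Dar64] J. N. Darroch, On the distribution of the number of successes in independent trials, *Ann. Math. Statist.* 35 (1964).

[DF89] M. Dyer and A. Frieze, The solution of some random NP-hard problems in polynomial expected time, *J. Algorithms* 10 (1989).

[Fri90] A. Frieze, On the independence number of random graphs, *Discrete Math.* 81 (1990).

[HMT11] N. Halko, P.-G. Martinsson and J. Tropp, Finding structure with randomness, *SIAM Rev.* 53 (2011).

[Lai17] P. Lairez, A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time, *Found. Comput. Math.* 17 (2017).

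[Mal94] G. Malajovich, On generalized Newton algorithms: quadratic convergence, path-following and error analysis, *Theoret. Comput. Sci.* 133 (1994).

[MS24] A. Montanari and E. Subag, On Smale's 17th problem over the reals, arXiv:2405.01735.

[MS26] A. Montanari and E. Subag, Tight Lipschitz hardness for solving random polynomial equations, arXiv:2611.28390.

[PPR19] G. Paouris, K. Phillipson and J. M. Rojas, A faster solution to Smale's 17th problem I: real binomial systems, arXiv:1901.09739.

[Ren92] J. Renegar, On the computational complexity and geometry of the first-order theory of the reals, Part I, *J. Symbolic Comput.* 13 (1992).

[Sma98] S. Smale, Mathematical problems for the next century, *Math. Intelligencer* 20 (1998).

[SS93] M. Shub and S. Smale, Complexity of Bézout's theorem I: geometric aspects, *J. Amer. Math. Soc.* 6 (1993).

[SST06] A. Sankar, D. Spielman and S.-H. Teng, Smoothed analysis of the condition numbers and growth factors of matrices, *SIAM J. Matrix Anal. Appl.* 28 (2006).

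[Sub21] E. Subag, Following the ground states of full-RSB spherical spin glasses, *Comm. Pure Appl. Math.* 74 (2021).

[Sub23] E. Subag, Concentration for the zero set of large random polynomial systems, arXiv:2303.11924.

[SW19] P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, *Electron. Commun. Probab.* 24 (2019).
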